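\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbB}{\mathbb B}\newcommand{\bbR}{\mathbb R}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cF}{\mathcal F}
\newcommand{\sB}{\mathsf B}\newcommand{\sX}{\mathsf X}\newcommand{\se}{\mathsf e}
\newcommand{\MM}{\mathsf M}\newcommand{\tH}{\widetilde H}
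\newcommand{\ba}{\mathbf a}\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\id}{id}

\title[Infinitely generated autoequivalence groups]{Infinitely generated autoequivalence groups of Hilbert schemes and generalised Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of derived autoequivalences of a projective hyperk\"ahler variety need not be finitely generated. For all large $n$, finite generation fails for the Hilbert scheme of $n$ points on any elliptic K3 surface with a section and Picard rank at least three, and for the $2n$-dimensional generalised Kummer variety of the square of any elliptic curve. In particular, Bridgeland's conjectural description of the group for K3 surfaces does not extend to higher dimensions. The symmetries responsible are commutators of flop functors which exist only locally on a certain contraction. We detect them with a version of the Gassner representation which is defined on all relative autoequivalences of a hypertoric slice.
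\end{abstract}

\maketitle

\section*{Introduction}
Varieties with trivial canonical bundle have large groups of derived autoequivalences, and most of these symmetries cannot be seen on the variety itself. For Abelian varieties, the whole group is known \cite{Orl}. For a K3 surface, Bridgeland \cite{Bri} conjectured that the cohomologically trivial autoequivalences form the fundamental group of a hyperplane complement in a period domain, and Bayer and Bridgeland \cite{BB} proved this in Picard rank one. As they explain, the conjecture identifies the group of all autoequivalences, up to shifts and finite index, with the fundamental group of the stringy K\"ahler moduli space. This is a quasi-projective orbifold, so the group should be finitely generated.

The higher dimensional counterparts of K3 surfaces are the hyperk\"ahler varieties, and many of their symmetries have been constructed. There are the equivalences induced from surfaces \cite{Plo}, the twists along $\bbP$-objects \cite{HT}, and the twists along $\bbP$-functors \cite{Add,Cau}. Examples of the last kind were found on Hilbert schemes of points and generalised Kummer varieties by Addington \cite{Add}, Meachan \cite{Mea} and Krug \cite{Kru}. Krug and Meachan \cite{KM} added another family, proved braid relations among the twists, and put forward the classification of the hidden symmetries of compact hyperk\"ahler varieties as the eventual aim of this line of work.

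What is known about the group as a whole resembles the surface case. By work of Taelman \cite{Tae} and Beckmann \cite{Bec}, the action on cohomology is governed by an arithmetic orthogonal group. The groups of biregular and birational automorphisms are finitely presented \cite{CF}. One is therefore led to ask whether finitely many constructions account for all autoequivalences, as they would if Bridgeland's picture held in every dimension. We show that they do not, for either of the two classical series of hyperk\"ahler varieties.

\subsection*{Summary of main results}
Let $\Sigma$ be a complex projective K3 or Abelian surface whose N\'eron--Severi lattice has rank at least three and contains a hyperbolic plane. For example, $\Sigma$ can be an elliptic K3 surface with a section and Picard rank at least three, or the square of an elliptic curve. Let $X$ be the Hilbert scheme $\Sigma^{[n]}$ in the K3 case and the generalised Kummer variety $K_n(\Sigma)\subset\Sigma^{[n+1]}$ in the Abelian case. Write $G^0\subset\Aut(\cD(X))$ for the subgroup acting trivially on $H^*(X,\bbQ)$.

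\begin{thm*}[\ref{main}]
There is an integer $n_0$, independent of $\Sigma$, such that for all $n\ge n_0$ the group $\Aut(\cD(X))$ is not finitely generated. Moreover, $G^0$ is not generated by finitely many conjugacy classes of $\Aut(\cD(X))$.
\end{thm*}

Thus no fundamental group of a quasi-projective orbifold surjects onto $\Aut(\cD(X))$, even up to shifts and finite index, and no finite list of $\bbP$-twists generates $G^0$ as a normal subgroup.

The following picture guides the proof, although no argument relies on it. At a point where three families of Mukai flops meet, the pure braid group $\bbZ\times F_2$ on three strands acts locally, with one linking number for each family. We find a contraction on which two of the linking numbers have to agree if a local symmetry is to extend globally. This condition cuts out $\bbZ\times\ker(F_2\to\bbZ)$, which is not finitely generated.

Since we have no classification of autoequivalences, even locally, the invariants must be defined on all of them. Let $\cG_Y$ be the group of all germs of relative autoequivalences at a point where three such families meet; see Sections \ref{subsec:relative} and \ref{subsec:models}.

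\begin{thm*}[\ref{local} \& \ref{brunnian}]
There are homomorphisms $\ell_{12},\ell_{13},\ell_{23}:\cG_Y\to\bbZ$ and a map $c:\cG_Y\to\bbZ[\xi^{\pm1}]$ which satisfy:
\[
c(\Phi\Psi)=c(\Phi)+\xi^{2\ell_{12}(\Phi)-2\ell_{23}(\Phi)}c(\Psi).
\]
The three linking numbers agree on every element invariant under exchanging two of the families. The elements which are trivial away from the common intersection of the families have image of infinite rank under $c$.
\end{thm*}

We transport this to a birational model of $X$ by deforming autoequivalences to non-algebraic twisted manifolds.

\begin{thm*}[\ref{quotient} \& \ref{conjugates}]
For $n\ge n_0$ there is a homomorphism:
\[
\nu:G^0\to\bbZ[\xi^{\pm1}],
\]
whose image has infinite rank, and which takes only finitely many values on each conjugacy class of $\Aut(\cD(X))$.
\end{thm*}

Several ideas are borrowed. Deforming a Fourier--Mukai kernel to a generic non-algebraic fibre is the method of Huybrechts, Macr\`i and Stellari \cite{HMS}. The description of hypertoric categories by hyperplane arrangements comes from \cite{MV,MW}, and the local flop functors are the window shifts of \cite{HLS}. The map $c$ imitates the reducible specialisation of the classical Gassner representation.

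\section{Preliminaries}
We work over $\bbC$ and write $\cD(X)$ for the bounded derived category of complexes with coherent cohomology. Tensoring with $L$ is denoted by $\MM_L$. All hyperk\"ahler manifolds are of $\mathrm{K3}^{[n]}$ or generalised Kummer type and have dimension $2n\ge4$.

\subsection{Rigid complexes}
Let $A$ be an $\mathbb N$-graded algebra with $A_0=\bbC^k$ which is finite over a finitely generated graded central subalgebra, and let $\hat A$ be its completion. Call a perfect complex $T$ \emph{rigid} if it is indecomposable and $\Hom(T,T[i])=0$ for $i\ne0$. The next lemma is standard; compare \cite{Ric,KMV}.

\begin{lem}\label{rigid}
Let $T$ be a rigid complex over $\hat A$.
\begin{enumerate}
\item For any $\bbZ^r$-grading of $A$ refining the given one, $T$ is the completion of a $\bbZ^r$-graded complex, which is unique up to a shift of the grading.
\item If an automorphism $\psi$ of $\hat A$ is joined to the identity by a connected algebraic family, then $\psi^*T\simeq T$.
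\item If $A=\tilde A/J$, where $J$ is generated by a homogeneous central regular sequence, then a minimal graded model of $T$ lifts to a complex over $\tilde A$ with the same terms, uniquely up to isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Let $\delta$ be a combination of the $r$ Euler derivations with $\bbQ$-linearly independent coefficients. Applying $\delta$ to the differential of a minimal model gives a class in $\Hom(T,T[1])=0$, so $\delta$ lifts to an operator commuting with the differential. The eigenspaces of its semisimple part give the grading, since indecomposability puts all the eigenvalues in one coset of $\bbZ^r$. The ring $\Hom(T,T)$ is local, so any isomorphism between the completions of two graded models has a homogeneous component which is an isomorphism.

(ii): By rigidity, the family of pull-backs is formally trivial at each point of the base. The Hom modules are finitely generated, so a formal trivialisation can be approximated by an actual morphism. By Nakayama's lemma, this is an isomorphism over a Zariski neighbourhood.

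(iii): Obstructions lie in $\Hom(T,T[2])$ and choices in $\Hom(T,T[1])$.
\end{proof}

We also use tilting theory in the following form \cite{Kel}. A functor from an additive category of projectives to a derived category, whose image has no negative extensions, extends to a dg functor on perfect complexes. The effect of such an extension on isomorphism classes of objects is uniquely determined.

\subsection{Relative autoequivalences}\label{subsec:relative}
Let $\cX\to S$ be a submersion of complex manifolds, and let $\pi:\cX\to\bar\cX$ be a small projective resolution, over $S$, of a space with rational singularities. For an open set $V\subset\bar\cX$, consider kernels on $\pi^{-1}V\times_S\pi^{-1}V$ which are supported on $\pi^{-1}V\times_V\pi^{-1}V$. A \emph{relative autoequivalence} over $V$ is an invertible such kernel, together with an isomorphism to $\cO_\Delta$ over the regular locus of $V$. Their isomorphism classes form a group $\cG(V)$.

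An invertible kernel has no negative self-extensions and has endomorphism ring $\cO(V)$. So the trivialisation removes all automorphisms, and the gluing theorem \cite[3.2.4]{BBD} shows that $\cG$ is a sheaf on $\bar\cX$. The same sheaf describes kernels which are twisted on both sides by the exponential of a class in $H^2(\cX,\cO)$. Indeed, $R^1\pi_*\cO=R^2\pi_*\cO=0$, so locally on $\bar\cX$ the additive gerbe has a trivialisation which is unique up to isomorphism.

\subsection{The extended Mukai lattice}
Let $X$ be a projective hyperk\"ahler variety, and set:
\[
\tH:=\bbQ\alpha\oplus H^2(X,\bbQ)\oplus\bbQ\beta\qquad\text{and}\qquad N:=\bbQ\alpha\oplus\NS(X)_\bbQ\oplus\bbQ\beta,
\]
where $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(\tH)=\wedge^2\tH$ acts on $H^*(X,\bbQ)$, with $\beta\wedge\lambda$ acting as cup product with $\lambda\in H^2$. The subring generated by $H^2$ embeds in $\mathrm{Sym}^n\tH$, and the point class is proportional to $\beta^n$.

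Taelman \cite{Tae} shows that derived equivalences respect this Lie algebra. As $\dim\tH$ is odd, we get an action of $\Aut(\cD(X))$ on $\tH$ by Hodge isometries of determinant one. He also identifies $\HH^2(X)$ equivariantly with $\bar\sigma\wedge\tH^{1,1}$, where $\sigma$ is the symplectic form. Here $H^2(\cO_X)$ corresponds to $\bbC\beta$ and $H^1(T_X)$ to $H^{1,1}$.

\begin{prop}\label{arithmetic}
Suppose that $X$ is derived equivalent to $\Sigma^{[n]}$ or $K_n(\Sigma)$, with $\Sigma$ as in the introduction. Then $\Aut(\cD(X))$ has a finite index subgroup $G\supset G^0$ such that $\Gamma:=G/G^0$ acts faithfully on $N$, trivially on $N^\perp$, and is a neat arithmetic subgroup of $\SO(N)$.
\end{prop}

\begin{proof}
We may assume that $X$ is one of these two varieties. Autoequivalences preserve the lattice in $H^*(X,\bbQ)$ given by topological K-theory. So their image in $\SO(\tH)$ lies in an arithmetic group, and it acts on the polarised Hodge structure $N^\perp$ through a finite group. An element acting trivially on $\tH$ preserves the Hodge and Lefschetz decompositions, hence a Hodge metric. So such elements form a finite subgroup of $\GL(H^*)$. Passing to a congruence subgroup gives everything except that $\Gamma$ is a lattice.

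Line bundles give a lattice in the horospherical group $\exp(\beta\wedge\NS(X)_\bbR)$. There is also an autoequivalence $g$ sending points to objects of non-zero rank, which means $(\beta,g\beta)\ne0$. On $\Sigma^{[n]}$, take the one induced by the spherical twist in $\cO_\Sigma$ \cite{Plo}. For $K_n(\Sigma)$, use the equivalence with the $\mathfrak S_{n+1}$-equivariant category of the Abelian variety $\ker(\Sigma^{n+1}\to\Sigma)$ \cite{Mea}, and conjugate an equivariant ample line bundle on its dual by the Fourier transform. Hence $\Gamma$ contains lattices in two opposite horospherical groups and is Zariski dense. A discrete Zariski dense subgroup of a simple group of real rank at least two which contains a horospherical lattice is itself a lattice \cite{BMi}.
\end{proof}

We need two theorems of Margulis \cite{Mar} on lattices in $\SO(2,m)$ for $m\ge3$. Their finite dimensional complex representations are completely reducible, and their infinite normal subgroups have finite index.

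\section{Hypertoric Slices}

\subsection{The local models}\label{subsec:models}
Let $d\in\{2,3\}$ and let $E=E_1\sqcup\dots\sqcup E_d$, where the \emph{blocks} $E_i$ have positive even cardinalities $m_i$. Put $h_e:=x_ey_e$ and $\mu_i:=\sum_{e\in E_i}h_e$, and consider the ring:
\[
C:=\bbC[x_e,y_e: e\in E]/(\mu_i-\mu_j).
\]
It is graded by total degree, and by $\bbZ^E$ with $\deg x_e=-\deg y_e=e$. Summing over the blocks gives a map $\wt:\bbZ^E\to\sX:=\bbZ^d/\bbZ(1,\dots,1)$, and so an $\sX$-grading. For $\theta_1>\dots>\theta_d$ we have the hypertoric resolution:
\[
Y:=\Proj\bigoplus_{k\ge0}C_{k\theta}\longrightarrow Y_0:=\Spec C_0,
\]
with line bundles $\cL_\chi$ for $\chi\in\sX=\Pic(Y)$ and $H^0(\cL_\chi)=C_\chi$. Define the \emph{window}:
\[
\cW:=\Bigl\{\chi\in\sX:\ -\tfrac{m_i+m_j}2<\chi_i-\chi_j\le\tfrac{m_i+m_j}2\ \text{ for } i<j\Bigr\}.
\]
By \cite{SV}, the sum of the $\cL_\chi$ with $\chi\in\cW$ is a tilting bundle. This remains true if $\cW$ is translated, and if $Y$ and $\cW$ are defined using two different orderings of $\{1,\dots,d\}$.

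If $d=2$ then $Y=T^*\bbP^{m_1+m_2-1}$. If $d=3$ then the singular locus of $Y_0$ consists of three \emph{branches} meeting only at the origin, where branch $(ij)$ is given by $x_e=y_e=0$ for $e\in E_i\cup E_j$. Let $k$ be the third index, and choose constants $c_e\ne0$ for $e\in E_k$ with sum zero. Near the corresponding point of the branch, $Y$ is the product of a polydisc and the slice:
\begin{equation}\label{slice}
x_e=1,\qquad y_e=c_e+\mu_i/m_k\qquad(e\in E_k),
\end{equation}
which is the model $Y_{ij}$ with the two blocks $E_i,E_j$.

In the setting of Section \ref{subsec:relative}, a point of $\bar\cX$ has \emph{type $d$} if the germ of $\pi$ there is isomorphic to $Y\times\bbC^l\to Y_0\times\bbC^l$ at the origin, with the map to $S$ given by some of the coordinates of $\bbC^l$. We call such an isomorphism a \emph{chart} and write $\cG_Y$ for the stalk of $\cG$.

Since the $m_i$ are even, $\wt$ also maps $(\bbZ+\frac12)^E$ to $\sX$. We use this set to index the $\bbZ^E$-graded line bundles on $Y$. That is, $P_p$ is $\cL_{\wt(p)}$, graded so that $\Hom(P_p,P_{p'})$ is the part of $C$ of degree $p'-p$.

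\begin{lem}\label{charts}
Let $\Phi\in\cG_Y$.
\begin{enumerate}
\item For each $p$ there is a unique complex $T_p$ on $Y$, graded by $\bbZ^E$ and total degree, which is graded isomorphic to $P_p$ over the regular locus of $Y_0$ and satisfies $\Phi(P_p\boxtimes\cO)\simeq T_p\boxtimes\cO$ over a neighbourhood of the origin. The $T_p$ determine $\Phi$.
\item Any automorphism $\psi$ of the germ which preserves each branch fixes the isomorphism classes of $P_p\boxtimes\cO$ and $T_p\boxtimes\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Use the tilting bundle to pass to modules over its endomorphism algebra $\Lambda$. The completion of $\Phi(P_p\boxtimes\cO)$ is rigid, and so is its restriction to $Y\times\{0\}$. By Lemma \ref{rigid}, the restriction comes from a graded complex $T_p$, whose deformation along $\bbC^l$ is formally trivial. Approximating a formal isomorphism gives an analytic one. Over the regular locus, $T_p$ is a graded line bundle isomorphic to $P_p$ up to a shift of the grading, and this fixes the shift. If $T_p\simeq P_p$ for all $p$, then the kernel of $\Phi$ is a single bimodule which is isomorphic to $\Lambda$ on one side. It is therefore reflexive, and its trivialisation extends from the regular locus.

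(ii): A line bundle is determined by its degrees $\chi_i-\chi_j$ on lines in the fibres over the branches (over the origin if $d=2$). So $\psi$ fixes each $\cL_\chi$, and lifts to an $\sX$-graded automorphism of the completion of $C\otimes\bbC[\bbC^l]$. Conjugating by dilations joins this automorphism to its linear part. The linear part preserves the span of the $\mu_i-\mu_j$, so it lies in $\GL_{m_1+m_2}\times\bbC^*\times\GL_l$ if $d=2$, and in $\prod_i\GL_{m_i}\times\bbC^*\times\GL_l$ if $d=3$. These groups are connected, and Lemma \ref{rigid}(ii) applies.
\end{proof}

In particular, the complexes $T_p$ attached to a section of $\cG$ are locally constant along the locus of points of type $d$. They depend on the chart only through the numbering of the branches.

\subsection{A representation of the local group}
The module $\Hom(P_p,P_{p'})$ is free of rank one over $\bbC[h]/(\mu_i-\mu_j)$, generated by a monomial $g_{pp'}$, and we have:
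\begin{equation}\label{composition}
g_{p'p''}\,g_{pp'}=g_{pp''}\prod h_e.
\end{equation}
The product has one factor $h_e$ for each hyperplane $\{p_e=j\}\subset\bbR^E$, with $j\in\bbZ$, which separates $p'$ from both $p$ and $p''$.

We deform this category by giving the coordinate hyperplanes their own parameters. Let $\bbB$ have the same objects, with $\Hom(P_p,P_{p'})=\bbC[h_e,z_e:e\in E]\,g_{pp'}$. Composition is given by \eqref{composition}, except that the hyperplane $\{p_e=0\}$ now contributes $z_e$. We recover the original category modulo the ideal $J:=(h_e-z_e,\ \mu_i-\mu_j)$.

The category $\bbB$ is $\bbZ^{2E}$-graded. In multiplicative notation, crossing $\{p_e=0\}$ has degree $v_e$, crossing any other $\{p_e=j\}$ has degree $u_e$, and $z_e,h_e$ have degrees $v_e^2,u_e^2$. For a translate $\cW'$ of $\cW$, let $\bbB_{\cW'}$ be the full subcategory of objects with weight in $\cW'$. Let $K_{\cW'}$ be the free $\bbZ[v_e^{\pm1}]$-module with one basis vector $P_\epsilon$ for each sign vector $\epsilon\in\{\pm\}^E$ of an object of $\bbB_{\cW'}$. It carries the form:
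\[
\langle P_\epsilon,P_{\epsilon'}\rangle:=\prod_{\epsilon_e\ne\epsilon'_e}v_e,
\]
which is antilinear in the first variable with respect to $v_e\mapsto v_e^{-1}$. The Gram matrix is the identity at $v=0$, so the form is non-degenerate on the span of any set of basis vectors. Thus $K_{\cW'}$ is obtained from the graded Grothendieck group of $\bbB_{\cW'}$, with the form given by the graded rank of Hom, by setting $u_e=1$ and dividing by the radical.

\begin{prop}\label{representation}
For any translates $\cW',\cW''$ of $\cW$, each $\Phi\in\cG_Y$ induces an isometry $K_{\cW'}\to K_{\cW''}$, compatibly with composition.
\end{prop}

\begin{proof}
Let $\wt(p)\in\cW'$, and write $T_p$ as a minimal complex of line bundles with weights in $\cW''$. By Lemma \ref{rigid}(iii), applied to a finite full subcategory, it lifts to a complex $\tilde T_p$ over $\bbB_{\cW''}$. The trivialisation of $\Phi$ identifies $\Hom^*(T_p,T_{p'})$ with $\Hom(P_p,P_{p'})$. By Nakayama's lemma, $\Hom^*(\tilde T_p,\tilde T_{p'})$ is then free of rank one over $\bbC[h,z]$ and sits in degree zero. So $\tilde T_p$ is rigid and admits a $\bbZ^{2E}$-grading.

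Let $O\subset\Spec\bbC[h,z]$ be the open set where $h_ez_e\ne0$ for all but at most one $e$. Its complement has codimension two, and the same holds inside $V(J)$. Locally on $O$, all but one coordinate of $p$ can be changed without changing the isomorphism class of $P_p$. Hence every object of $\bbB$ is locally isomorphic to one in $\bbB_{\cW''}$, and we can compare $\tilde T_p$ with $P_p$ there. They are isomorphic near $O\cap V(J)$, by rigidity, because the points of $Y_0$ above this set are regular. The locus where they are locally isomorphic is open and invariant under the grading torus, and the closure of every orbit in $O$ meets $O\cap V(J)$. So this locus is all of $O$.

Therefore $\Hom(P_p,\tilde T_p)$ is an equivariant line bundle on $O$, and we normalise the grading of $\tilde T_p$ to make it trivial. The resulting isomorphisms $P_p\simeq\tilde T_p$ over $O$ are unique up to scalars, and can be scaled to reduce to the given ones modulo $J$. By Hartogs' theorem, they induce graded isomorphisms:
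\[
\Hom(P_p,P_{p'})\xrightarrow\sim\Hom(\tilde T_p,\tilde T_{p'}),
\]
which respect composition. We obtain a fully faithful graded functor $\tilde\Phi$ on perfect complexes, which reduces to $\Phi$ modulo $J$. Now $\tilde\Phi\tilde\Psi(P_p)$ is a normalised lift of $\Phi\Psi(P_p)$, and such lifts are unique. This gives compatibility with composition. It also shows that $\tilde\Phi$ is an equivalence, so that it preserves the radical.
\end{proof}

We write $K:=K_\cW$ and let $\rho:\cG_Y\to\GL(K)$ be the resulting representation. Set $\Phi^\chi:=\MM_{\cL_\chi}\Phi\,\MM_{\cL_\chi}^{-1}$.

\begin{lem}\label{propagation}
For each $\Phi\in\cG_Y$ there is a constant $R_\Phi$ with the following property. Let $\chi\in\sX$, let $p$ have weight in $\cW+\chi$ and sign vector $\epsilon$, and let $Q\in K_{\cW+\chi}$ be the image of $P_\epsilon$ under $\Phi^\chi$. If $|p_e|>R_\Phi$, then $Q$ only involves sign vectors which agree with $\epsilon$ at $e$. If this holds for every $e$, then $Q=P_\epsilon$.
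\end{lem}

\begin{proof}
The complexes involved are all translates of finitely many, one for each weight in $\cW$. So their terms $P_{p'}$ satisfy $|p'_e-p_e|\le R_\Phi$ for some constant, which proves the first claim. In the second case $Q=\lambda P_\epsilon$ with $\bar\lambda\lambda=1$, so $\lambda$ is a monomial up to sign. It is the class at $u=1$ of the complex $\Hom^*(P_p,\tilde T_p)$. This complex is trivial on $O$, so it has rank one and trivial determinant. Hence $\lambda=1$.
\end{proof}

We call a block \emph{positive}, \emph{negative} or \emph{mixed} for $\epsilon$, according to the signs which occur in it. On a mixed block, any integer sum can be achieved with the given signs and arbitrarily large entries.

\begin{cor}\label{far}
If all the $|\chi_i-\chi_j|$ with $i\ne j$ are large enough in terms of $\Phi$, then $\rho(\Phi^\chi)=1$.
\end{cor}

\begin{proof}
Let $\epsilon$ occur in $\cW+\chi$. If $E_i$ is positive and $E_j$ is negative, then $\chi_i-\chi_j\ge0$, so this difference is large. Thus $\chi$ has a representative in $\bbZ^d$ which is very positive on the positive blocks and very negative on the negative ones. So $\epsilon$ is the sign vector of some $p$ of weight $\chi$ with all entries large. By Lemma \ref{propagation}, $\Phi^\chi$ acts trivially on $K_{\cW+\chi}$. By Proposition \ref{representation}, this action is conjugate to $\rho(\Phi^\chi)$.
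\end{proof}

\subsection{Linking numbers}
A sign vector occurs in $\cW$ if and only if no negative block precedes a positive one; in that case $p=\epsilon/2$ represents it. Lemma \ref{propagation} gives two properties of $\rho(\Phi)$:
\begin{itemize}
\item[(A)] it fixes $P_\epsilon$, unless $\epsilon$ has both a positive and a negative block;
\item[(B)] if $E_k$ is mixed for $\epsilon$, then $\rho(\Phi)P_\epsilon$ only involves sign vectors equal to $\epsilon$ on $E_k$.
\end{itemize}
By (B), the span $K^{\rm mix}$ of the $P_\epsilon$ with some mixed block is invariant. The quotient $K/K^{\rm mix}$ has basis $P_{\epsilon_0},\dots,P_{\epsilon_d}$, where $\epsilon_a$ is positive on the first $a$ blocks and negative on the others.

We describe the orthogonal complement of $K^{\rm mix}$ over the fraction field. Regard $P_\epsilon$ as a tensor product of vectors $P_\pm$, one for each $e$, and put:
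\[
q_i:=-\prod_{e\in E_i}v_e,\qquad \sigma_i^\pm:=\bigotimes_{e\in E_i}(P_\pm-v_eP_\mp),\qquad \se_i^\pm:=\frac{\sigma_i^\pm+q_i\sigma_i^\mp}{1-q_i^2}.
\]
The vector $\sigma_i^\pm$ pairs to zero with every basis vector of the block except the constant one of sign $\pm$. Since $m_i$ is even, this basis vector has coefficient $1$ in $\se_i^\pm$, and the opposite constant vector has coefficient $0$. Therefore the vectors:
\[
\se_a:=\se_1^+\otimes\dots\otimes\se_a^+\otimes\se_{a+1}^-\otimes\dots\otimes\se_d^-\qquad(0\le a\le d),
\]
lie in the span of $K$, are congruent to $P_{\epsilon_a}$ modulo $K^{\rm mix}$, and form a basis of the right orthogonal of $K^{\rm mix}$. Up to a common factor, $\langle\se_a,\se_b\rangle=\langle\se_b,\se_a\rangle=q_{a+1}\cdots q_b$ for $a\le b$. It follows that:
\begin{equation}\label{matrix}
\rho(\Phi)\se_a=\sum_bg_{ba}\se_b,
\end{equation}
where $(g_{ba})$ is the matrix of $\rho(\Phi)$ on $K/K^{\rm mix}$. In particular, it is invertible over $\bbZ[v_e^{\pm1}]$. By (A), the vectors $\se_0$ and $\se_d$ are fixed.

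\begin{lem}\label{two}
Let $d=2$. Consider an isometry of $K$, possibly with further Laurent variables adjoined, which fixes every basis vector other than $P_{\epsilon_1}$. Then its determinant is $(q_1q_2)^{2\ell}$ for some $\ell\in\bbZ$. The isometry is determined by $\ell$ and does not involve the further variables.
\end{lem}

\begin{proof}
Write the image of $\se_1$ as $a\se_0+\lambda\se_1+b\se_2$. The determinant $\lambda$ is a unit, so it is a monomial up to sign. Pairing with the fixed vectors $\se_0,\se_2$ gives:
\[
a+\lambda q_1+bq_1q_2=q_1\qquad\text{and}\qquad aq_1q_2+\lambda q_2+b=q_2.
\]
These equations determine $a$ and $b$, and yield $a(1-q_1^2q_2^2)=(1-\lambda)q_1(1-q_2^2)$. So $1-q_1^2q_2^2$ divides $1-\lambda$, which forces $\lambda=(q_1q_2)^{2\ell}$.
\end{proof}

For $d=2$ this defines a homomorphism $\ell:\cG_Y\to\bbZ$, the \emph{linking number}. It does not depend on how $E$ is split into two even blocks, since the substitution $(x_e,y_e,p_e)\mapsto(y_e,-x_e,-p_e)$ moves $e$ from one block to the other. By Lemma \ref{charts}, a section of $\cG$ has a well-defined linking number on each connected set of points of type $2$.

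From now on let $d=3$. Write $\ell_{ij}(\Phi)$ for the linking number along branch $(ij)$, and $\rho_{ij}(\Phi)\in\GL(K_{ij})$ for the corresponding isometry.

\begin{lem}\label{forget}
Let $\{i,j,k\}=\{1,2,3\}$. At $q_k=1$, the map which deletes the $k$th tensor factor of each $\se_a$ intertwines the matrices \eqref{matrix} of $\rho(\Phi)$ and $\rho_{ij}(\Phi)$.
\end{lem}

\begin{proof}
Let $\gamma$ be a mixed sign vector on $E_k$. We first show that:
\begin{equation}\label{product}
\rho(\Phi)(x\otimes P_\gamma)=\rho_{ij}(\Phi)(x)\otimes P_\gamma\qquad\text{for }x\in K_{ij}.
\end{equation}
By (B), $\rho(\Phi)$ preserves $K_{ij}\otimes P_\gamma$, and by (A) it satisfies the hypothesis of Lemma \ref{two} there. So it is enough to check \eqref{product} after setting $v_e=1$ for $e\in E_k$. This specialisation is induced by the functor which forgets the coordinates in $E_k$ and sets $h_e=z_e=1$ for $e\in E_k$. Because $\tilde T_p$ is graded, substituting any other units for these variables gives an isomorphic complex. Hence the image of $\tilde T_p$ is the normalised lift of the restriction of $T_p$ to the slice \eqref{slice}, which proves \eqref{product}.

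Now multiply \eqref{matrix} by $1-q_k^2$ and set $q_k=1$. Both $\se_k^+$ and $\se_k^-$ turn into $\sigma_k^++\sigma_k^-$, which at $q_k=1$ is a non-zero combination of mixed vectors. The claim follows from \eqref{product}.
\end{proof}

When $m_1=m_3$, choose an involution $e\mapsto e'$ of $E$ which exchanges $E_1$ with $E_3$ and fixes $E_2$. Then $x_e\leftrightarrow y_{e'}$ defines an involution $\iota$ of $Y$ which exchanges the branches $(12)$ and $(23)$.

\begin{thm}\label{local}
There is a map $c:\cG_Y\to\bbZ[\xi^{\pm1}]$, depending only on $\rho(\Phi)$, such that:
\begin{equation}\label{cocycle}
c(\Phi\Psi)=c(\Phi)+\xi^{2\ell_{12}(\Phi)-2\ell_{23}(\Phi)}c(\Psi).
\end{equation}
If $m_1=m_3$ and $\iota^*\Phi=\Phi$, then $\ell_{12}(\Phi)=\ell_{23}(\Phi)=\ell_{13}(\Phi)$.
\end{thm}

\begin{proof}
Choose one element in each block, compatibly with $\iota$ if $m_1=m_3$. Send the three corresponding variables $v_e$ to $-\xi,-1,-\eta$ and all the others to $1$, so that $(q_1,q_2,q_3)=(\xi,1,\eta)$. Then Lemma \ref{forget} reads:
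\begin{align*}
g_{11}+g_{21}&=g_{12}+g_{22}=(\xi\eta)^{2\ell_{13}},\tag{$k=2$}\\
g_{11}&=\xi^{2\ell_{12}}\quad\text{and}\quad g_{12}=0\quad\text{at }\eta=1,\tag{$k=3$}\\
g_{22}&=\eta^{2\ell_{23}}\quad\text{and}\quad g_{21}=0\quad\text{at }\xi=1.\tag{$k=1$}
\end{align*}
Work modulo $\se_0$ and $\se_3$. By the first line, $\se_1-\se_2$ is an eigenvector with eigenvalue $g_{11}-g_{12}=g_{22}-g_{21}$. This is a unit of $\bbZ[\xi^{\pm1},\eta^{\pm1}]$, so the other two lines give:
\begin{equation}\label{eigenvalue}
g_{11}-g_{12}=\xi^{2\ell_{12}}\eta^{2\ell_{23}}.
\end{equation}
Define $c(\Phi):=g_{12}(\xi,\xi^{-1})$. At $\eta=\xi^{-1}$ we have $\se_2\mapsto\se_2+c(\Phi)(\se_1-\se_2)$, and \eqref{cocycle} follows from \eqref{eigenvalue}.

The involution $\iota$ preserves $\cW$ and lifts to $\bbB$ by $p_e\mapsto-p_{e'}$. It exchanges $\se_1$ with $\se_2$ and $\xi$ with $\eta$. So if $\Phi$ is invariant, then $\ell_{12}=\ell_{23}$, and $g_{12}=g_{21}$ at $\eta=\xi$. Subtracting \eqref{eigenvalue} from the first line then gives:
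\[
\xi^{4\ell_{13}}-\xi^{4\ell_{12}}=2g_{12}(\xi,\xi).
\]
The right-hand side has even coefficients, so $\ell_{13}=\ell_{12}$.
\end{proof}

\subsection{Commutators of window shifts}

\begin{thm}\label{brunnian}
There are elements $\Xi_j\in\cG_Y$, for $j\in\bbZ$, which are trivial away from $\{0\}\times\bbC^l$ and for which the $c(\Xi_j)$ are linearly independent over $\bbZ$.
\end{thm}

\begin{proof}
Let $Y^+$ and $\cW^+$ be defined by the ordering $2,1,3$. Each of the windows $\cW,\cW^+$ gives an equivalence $\cD(Y)\to\cD(Y^+)$ over $Y_0$ which matches the line bundles in that window. Let $\tau$ be the first followed by the inverse of the second. It is trivial away from branch $(12)$, since $Y$ and $Y^+$ agree there. It fixes $\cL_\chi$ for $\chi\in\cW\cap\cW^+$, so $\rho(\tau)$ fixes $P_{\epsilon_2}$. Thus $\ell_{23}(\tau)=0$ and $c(\tau)=0$.

On the slice $Y_{12}$, the functor $\tau$ restricts to the analogous functor for $d=2$. Put $m=m_1+m_2$ and $p=\epsilon_1/2$. The image of $P_p$ is computed in two steps. First resolve $P_p$ on the flop by the Koszul complex of its homogeneous coordinates, which ends in $P_{-p}$. Then resolve $P_{-p}$ on $Y_{12}$ by the other Koszul complex, which ends in $P_p$. So $P_p$ occurs exactly once, with its total degree shifted by $\pm2m$. All terms lie in the cube $\{\pm\frac12\}^m$, so the lift to $\bbB$ does not involve the degrees $u_e$. By Lemma \ref{two}, $\ell_{12}(\tau)=\pm1$.

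In the same way, the ordering $1,3,2$ gives an element $\tau'$ which is trivial away from branch $(23)$, fixes $P_{\epsilon_1}$, and has $\ell_{23}(\tau')=\pm1$. Put $\lambda:=\xi^{2\ell_{12}(\tau)}$ and $\lambda':=\xi^{-2\ell_{23}(\tau')}$. Then $c(\tau')=1-\lambda'$ by \eqref{eigenvalue}. The two branches meet only at the origin, so:
\[
\Xi_j:=\tau^j(\tau\tau'\tau^{-1}\tau'^{-1})\tau^{-j}
\]
is trivial elsewhere. By \eqref{cocycle}, we have $c(\Xi_j)=\lambda^j(\lambda-1)(1-\lambda')$.
\end{proof}

\section{Hyperk\"ahler Varieties}

\subsection{A contraction with two equal linking numbers}
The contraction comes from a wall with four collinear indecomposable classes.

\begin{lem}\label{lattice}
For every large enough integer $m$ there is a lattice $H=\bbZ\ba_0\oplus\bbZ\bu$ of signature $(1,1)$ in which the classes $\ba_i:=\ba_0+i\bu$ and $\bv:=3\ba_0+5\bu$ satisfy:
\begin{enumerate}
\item $\bv^2=2m$, and $(\ba_i,\ba_j)$ is even and at least $6$ for $0\le i,j\le3$;
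\item if $\ba=r\ba_0+k\bu\ne0$ has $\ba^2\ge-2$ and $(\ba,\bv)\ge0$, then $r\ge1$, and $0\le k\le3$ if $r=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $(\ba_i,\ba_j):=2(-e\,ij+f(i+j)+g)$, so that $\bv^2=2(-25e+30f+9g)$. At $(e,f,g)=(2,3,4)$, the pairings in (i) are positive and $\bu^2,\ba_{-1}^2,\ba_4^2$ are negative. Moreover, the form is negative on all non-zero real vectors with $r\le0$ and $(\ba,\bv)\ge0$. These conditions are open and invariant under scaling. So all large integral triples in a narrow cone around $(2,3,4)$ satisfy (ii) and the inequalities in (i); for $r=1$, use that $\ba_k^2$ is concave in $k$. As $\gcd(25,30,9)=1$, these triples realise every large $m$.
\end{proof}

\begin{prop}\label{contraction}
Let $\Sigma$ be as in the introduction, and let $n$ be large. Then $\Sigma^{[n]}$, respectively $K_n(\Sigma)$, is birational to a projective hyperk\"ahler variety $X$ with a small projective contraction $\pi:X\to\bar X$ of relative Picard rank one. The variety $\bar X$ has connected strata $Z_0,\dots,Z_3$ of points of type $2$, and connected strata $Z_{023},Z_{113},Z_{122}$ of points of type $3$, such that:
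\begin{enumerate}
\item the general points of the three branches along $Z_{ijk}$ lie in $Z_i$, $Z_j$ and $Z_k$;
\item along $Z_{113}$ and $Z_{122}$, the two branches with the same label are $(12)$ and $(23)$, and they are exchanged by monodromy;
\item $Z_{023}$ is compact, and it is the locus where three distinct irreducible components of the singular locus meet. Along it, branch $(13)$ is the one labelled by $Z_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $m=n-1$ in the K3 case and $m=n+1$ in the Abelian case. The algebraic Mukai lattice of $\Sigma$ contains two orthogonal hyperbolic planes, one of which is $H^0\oplus H^4$. Completing $\bv$ to a basis of $H$, we can therefore embed $H$ primitively with $\bv=(1,0,-m)$. Let $\omega\in H^\perp_\bbR$ be a very general algebraic class of positive square. By Lemma \ref{lattice}(ii), no $(-2)$-class is orthogonal to both $\bv$ and $\omega$. So, for the right sign of $\omega$, there is a stability condition $\sigma_0$ in Bridgeland's component with central charge $(-\bv+i\omega,\,\cdot\,)$ \cite{Bri}.

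We use the following facts from \cite{BM1,BM2} for K3 surfaces and \cite{MYY,Yos} for Abelian surfaces. For generic $\sigma$ and $\ba^2>0$, the moduli space $M_\sigma(\ba)$ is a non-empty irreducible projective variety. For primitive $\ba$ it is smooth of dimension $\ba^2+2$, and its birational class does not depend on $\sigma$. In the Abelian case, the determinants of an object and of its Fourier transform define a map to $\Sigma\times\hat\Sigma$, additive on direct sums. For primitive $\ba$ with $\ba^2\ge6$, this is the Albanese map, and it is an \'etale locally trivial fibration with connected fibres.

Choose a generic $\sigma$ near $\sigma_0$, and let $X$ be $M_\sigma(\bv)$ or its Albanese fibre. Let $\pi$ be the contraction which identifies objects that are S-equivalent for $\sigma_0$. As $\omega$ varies, the corresponding nef classes span $H^\perp\subset\bv^\perp=\NS(X)$. So all contracted curves are dual to multiples of a generator $D$ of $H\cap\bv^\perp$.

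The $\sigma_0$-stable factors of an object of class $\bv$ have classes as in Lemma \ref{lattice}(ii). Since $r=3$ for $\bv$, the only non-trivial decompositions are:
\[
\ba_i+(\bv-\ba_i),\qquad \ba_0+\ba_2+\ba_3,\qquad \ba_1+\ba_1+\ba_3,\qquad \ba_1+\ba_2+\ba_2.
\]
Let $Z_i$ and $Z_{ijk}$ be the corresponding loci of polystable objects with pairwise non-isomorphic summands. Every $\sigma_0$-semistable object of class $\ba_i$ is stable, and the $\sigma_0$-stable objects of class $\bv-\ba_i$ form an open subset of $M_\sigma(\bv-\ba_i)$. Hence all these loci are connected, and so are the double covers of $Z_{113}$ and $Z_{122}$ given by ordering the summands. In the Abelian case we also use that a factor $M_\sigma(\ba_i)$ has connected Albanese fibres. The locus $Z_{023}$ is compact.

Near a polystable object, $M_\sigma(\bv)\to M_{\sigma_0}(\bv)$ is isomorphic to the resolution of the Nakajima variety of its Ext-quiver \cite{AS,Dav}. For our loci the dimension vector is $(1,1)$ or $(1,1,1)$. The number of edges between two vertices is the Mukai pairing, which is even and positive, and the loops contribute a smooth factor. These are the models of Section \ref{subsec:models}. The Albanese map is submersive on each stratum, so passing to its fibre only changes the smooth factor.

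In a triangle, each branch is obtained by cutting off one vertex, which gives (i). The stability weights of the three vertices are $\theta_1-\theta_2$, $\theta_2-\theta_3$ and $\theta_3-\theta_1$, up to a common sign depending on the orientation. So branch $(13)$ belongs to the vertex whose weight has the opposite sign to the other two. The weight of $\ba_i$ is proportional to $3i-5$, which identifies the branches in (ii) and (iii). Finally, the singular locus is the union of the closures of the $Z_i$, and every point in the closure of $Z_i$ has a summand of class $\ba_i$. This completes (iii). It also shows that the singular locus has codimension at least four, so the symplectic resolution $\pi$ is small.
\end{proof}

Birational hyperk\"ahler varieties of these two deformation types are derived equivalent \cite{MSYZ,DWZ}. So from now on $X$ denotes the variety in Proposition \ref{contraction}, and $G$ and $\Gamma$ are as in Proposition \ref{arithmetic}. We take $D$ to be $\pi$-ample and set:
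\[
\Pi:=\bbQ\beta\oplus\bbQ D\subset N.
\]
Note that $D^2<0$ and that $X$ has Picard rank at least four.

\subsection{Deforming autoequivalences}
Formal deformations of the category of coherent sheaves on $X$ are controlled by Hochschild cohomology \cite{LV}. They are unobstructed by \cite{Kon,BK}, and $\HH^1(X)=0$. So there is a universal deformation over $\sB=\Spec R$, where $R$ is a power series ring with tangent space $\HH^2(X)$. It contains the smooth divisor:
\[
S_0:=\Def(X)\times H^2(\cO_X),
\]
which parametrises complex manifolds $X_s$ with a gerbe $\exp(b\bar\sigma_s)$. Let $S\subset S_0$ be the divisor where $D$ remains of type $(1,1)$. We use the same letters for these analytic germs, their completions, and small representatives. Over $S$, the contraction extends to a locally trivial family $\pi:\cX\to\bar\cX$ with K\"ahler fibres \cite{BL}. This family is topologically trivial as a stratified space, so Proposition \ref{contraction}(i)--(iii) holds for each fibre.

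\begin{prop}\label{formal}
The group $\Aut(\cD(X))$ acts on $\sB$, in such a way that the kernel of $g$ lifts uniquely to an invertible kernel over the graph of $g$. The subgroup $G^0$ acts trivially. Moreover, $\sB$ is $\Gamma$-equivariantly isomorphic to the completion of $\tH^{1,1}$ at the origin, and under this isomorphism $S_0=\beta^\perp$ and $S=\Pi^\perp$.
\end{prop}

\begin{proof}
The first statement is as in \cite{Tod,ABP}. If $\cK$ is the kernel of $g$, then either factor identifies $\Ext^*(\cK,\cK)$ with $\HH^*(X)$. Given a lift of $\cK$ and a small extension of the base, the obstruction to lifting further lies in $\Ext^2(\cK,\cK)$ \cite{Low}. Changing the deformation of the target by a class in $\HH^2(X)$ changes the obstruction by the same class. So exactly one deformation of the target makes it vanish, and the lift is then unique because $\Ext^1(\cK,\cK)=0$. Uniqueness gives compatibility with composition, and hence invertibility. The action on the tangent space is the usual one on $\HH^2(X)$.

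If $g\in G^0$, then $\cK$ has the Chern character of $\cO_\Delta$, which stays of Hodge type along the diagonal of $\Def(X)\times\Def(X)$. The semiregularity map of $\cK$ is the action of $\HH^2(X)$ on this class. It is injective, because $\HH^2(X)$ acts faithfully on $H^*(X,\bbC)$. A semiregular perfect complex lifts as long as its Chern character stays of Hodge type \cite{Pri}, so $g$ fixes $\Def(X)\subset\sB$ pointwise. Since $G^0$ is normal, it also fixes all $G$-translates of $\Def(X)$. Their tangent spaces $\gamma H^{1,1}$ have Zariski dense union in $\tH^{1,1}$. For $r\in R$, the lowest order term of $g^*r-r$ would vanish on this union, so $g^*r=r$.

Thus $\Gamma$ acts on $R$. By complete reducibility, the map $\mathfrak m\to\mathfrak m/\mathfrak m^2$ has an equivariant splitting, which linearises the action. A non-trivial line bundle $L$ with $\MM_L\in G$ fixes the divisor in $S_0$ along which $L$ extends. Its fixed locus is $\langle\beta,c_1(L)\rangle^\perp$, which is irreducible of the same dimension, so the two coincide. Taking a multiple of $D$ gives $S=\Pi^\perp$, and varying $L$ gives $S_0=\beta^\perp$.
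\end{proof}

\begin{lem}\label{convergence}
If $g$ preserves $W\in\{S_0,S\}$, then its action on $W$ and its kernel over $W$ converge. That is, we have a holomorphic family of twisted equivalences $g_s$ from $X_s$ to $X_{gs}$. Their kernels have constant class in topological K-theory.
\end{lem}

\begin{proof}
Represent the kernel by a bounded complex of vector bundles with total Dolbeault operator $\mathbb D$. A point of $W\times W$ gives a Beltrami differential $\varphi$ and a $(0,2)$-form $b$ on $X\times X$, both depending holomorphically on the point. A twisted deformation of the kernel is a solution of:
\[
(\mathbb D+\nabla_\varphi+A)^2=b\cdot\id,
\]
where $A$ is an endomorphism-valued form of total degree one \cite{Blo}. The complex defined by $[\mathbb D,\,\cdot\,]$ is elliptic and has no first cohomology, so Kuranishi's method applies; compare \cite{Wei}. Namely, the implicit function theorem gives a unique small coexact $A$, holomorphic in the parameters, which solves the equation modulo $\ker\mathbb D^*$. By the Bianchi identity, the full equation holds exactly where the harmonic part of the error vanishes. This is a closed analytic subspace of $W\times W$ whose completion is the locus where the kernel lifts formally, that is, the graph of $g$. The same applies to $g^{-1}$, and the two composites are deformations of the rigid kernel $\cO_\Delta$. The underlying graded smooth bundle does not change.
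\end{proof}

Let $G_\Pi\subset G$ be the stabiliser of $\Pi$. It contains $G^0$ and preserves $S$. Since $\Gamma$ is neat, it fixes $\beta\wedge D$, so it commutes with cup product by $D$.

\begin{prop}\label{generic}
Let $g\in G_\Pi$. Over the complement $S^\circ$ of a proper analytic subset of $S$, we have:
\[
g_s\simeq\psi_{s*}\circ\MM_{L_s}\circ g'_s[i],
\]
where $\psi$ is a family of isomorphisms $X_s\to X_{gs}$ compatible with $\pi$, $L$ is a twisted line bundle, and $g'$ is a section of $\cG$ over $\bar\cX|_{S^\circ}$. If $g\in G^0$, then $\psi$ and $L$ are trivial, and $g_s$ is a shift for general $s\in S_0$.
\end{prop}

\begin{proof}
The set of $s$ for which some $g_s(\cO_x)$ is not supported on finitely many fibres of $\pi$ is analytic. Suppose it is all of $S$. Choose such an $x$ holomorphically over some open subset of $S$, and filter the cohomology sheaves of $g_s(\cO_x)$ by dimension. After shrinking the open set, we get a flat family of twisted sheaves $\cF_s$ whose support cycle $\zeta$ has a component not contracted to a point.

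The points where $X_s$ is projective and the gerbe is trivial are dense in $S$. Indeed, the image of $H^2(X_s,\bbZ)$ in $H^2(\cO_{X_s})$ is dense for a very general projective $X_s$ of Picard rank two. At such a point, $\cF_s$ is an ordinary sheaf which deforms in the direction of the gerbe. The obstruction to this is $\bar\sigma_s\cdot\id\in\Ext^2(\cF_s,\cF_s)$ \cite{Tod}. Multiplying by a power of the Atiyah class and taking the trace gives $\bar\sigma_s\cup[\zeta]=0$. These $\bar\sigma_s$ span $D^\perp\subset H^2(X,\bbC)$. So $[\zeta]$ is annihilated by the pull-back of a K\"ahler class of $\bar X_s$, which is a contradiction.

Apply this to $g$ and $g^{-1}$. Simple objects have connected support, so over some $S^\circ$ each $g_s^{\pm1}(\cO_x)$ is supported on a single fibre. This defines holomorphic maps $X_s\to\bar X_{gs}$ and $X_{gs}\to\bar X_s$. For very general $s$ the targets contain no curves, because every curve class is dual to a multiple of $D$. Hence both maps factor through $\pi$, for all $s\in S^\circ$ by continuity, and give mutually inverse isomorphisms between $\bar X_s$ and $\bar X_{gs}$. Let $\psi_s$ be the induced bimeromorphic map.

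Over the regular locus, $g_s(\cO_x)$ is a simple object supported at a point with no negative self-extensions, so it is a shifted skyscraper sheaf. There the kernel is a shifted twisted line bundle $L_s$ on the graph of $\psi_s$. Since $\pi$ is small and the topological class of the kernel is constant, $g$ acts on $H^*/H^{>2}$ as $\pm\psi_*\circ\exp(c_1(L))$, with $c_1(L)\in H^2(X,\bbZ)$. As $g$ commutes with cup product by $D$, we get $\psi_*D=D$. So $\psi$ is an isomorphism, $L$ extends by taking a reflexive hull, and we obtain the factorisation.

Now let $g\in G^0$. The same argument works over $S_0$, with $D=0$ and $\pi=\id$. It shows that $g_s$ is generically a shift of $\psi_*\MM_L$, where $c_1(L)=0$ and $\psi$ acts trivially on cohomology. For our two deformation types such an automorphism is the identity \cite{Bea,HTs,Ogu}. Hence $g_s$ is a shift for general $s\in S_0$. The support of its kernel therefore contains the diagonal for every $s$. So $\psi=\id$ over $S^\circ$ as well, and $L$ is an untwisted line bundle with $c_1(L)=0$.
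\end{proof}

\subsection{An Abelian quotient of infinite rank}
Number the branches along $Z_{023}$ so that $(12)$ is labelled by $Z_2$ and $(23)$ by $Z_3$. Let $\Phi$ be a section of $\cG$ over $\bar\cX|_{S^\circ}$, where $S^\circ$ is the complement of any proper analytic subset. The strata of $\bar\cX$, and the double covers of $Z_{113}$ and $Z_{122}$, remain connected over $S^\circ$. So $\Phi$ has a linking number $\ell_i$ along each $Z_i$, and a value $c(\Phi)$ along $Z_{023}$.

By Proposition \ref{contraction}(ii) and Lemma \ref{charts}, the germs of $\Phi$ along $Z_{113}$ and $Z_{122}$ are invariant under $\iota$. Theorem \ref{local} gives $\ell_1=\ell_3$ from the first stratum and $\ell_1=\ell_2$ from the second. Hence $\ell_2=\ell_3$, and by \eqref{cocycle} we conclude that:
\begin{equation}\label{additive}
c:\cG(\bar\cX|_{S^\circ})\to\bbZ[\xi^{\pm1}]\quad\text{is a homomorphism.}
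\end{equation}
For $\Phi\in G^0$, set $\nu(\Phi):=c(\Phi')$, where $\Phi'$ is the section given by Proposition \ref{generic}.

\begin{thm}\label{quotient}
The map $\nu:G^0\to\bbZ[\xi^{\pm1}]$ is a homomorphism whose image has infinite rank.
\end{thm}

\begin{proof}
It is a homomorphism by \eqref{additive} and the uniqueness of deformations of kernels. By Lemma \ref{charts}, the element $\Xi_j$ of Theorem \ref{brunnian} is the same in all charts along $Z_{023}$ with our numbering. It is trivial away from this closed stratum, so it extends by the identity to a section of $\cG$ over all of $\bar\cX$. This is a family of twisted kernels over $S$. By GAGA, its central fibre is an autoequivalence $\Phi_j$ of $\cD(X)$.

The kernel of $\Phi_j$ differs from $\cO_\Delta$ only over the exceptional locus, which has codimension at least two. So $\Phi_j$ fixes $H^{4n}$ and $H^{4n-2}$, that is, the classes $\beta^n$ and $\beta^{n-1}\lambda$ for $\lambda\in H^2$. It therefore acts trivially on $\tH$. By Proposition \ref{arithmetic}, some power $\Phi_j^k$ with $k>0$ lies in $G^0$, and $\nu(\Phi_j^k)=k\,c(\Xi_j)$.
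\end{proof}

\subsection{The values on a conjugacy class}
An infinite rank quotient of $G^0$ does not by itself prevent finite generation of the whole group; this already happens for K3 surfaces \cite{BB}. We have to control $\nu$ on conjugates.

\begin{lem}\label{parabolic}
For $\Phi\in G^0$, the set $\{\nu(g^{-1}\Phi g):g\in G_\Pi\}$ is finite.
\end{lem}

\begin{proof}
Factorise $g$ as in Proposition \ref{generic}. By \eqref{additive}, conjugation by $g'$ does not change $c$. By Proposition \ref{contraction}(iii), $\psi$ preserves $Z_{023}$, so by Lemma \ref{charts} it can only change the numbering of the branches there. Locally, $L$ is some $\cL_\chi$. Classes in $D^\perp$ have degree zero on contracted curves, so $\chi$ is a rational multiple of the ample class $D$. By Corollary \ref{far}, all but finitely many such $\chi$ give the value zero.
\end{proof}

For $\Phi\in G^0$, let $\cK_R$ be the lift of its kernel over $\sB$. Passing to the limit over Artinian quotients, the Hom complexes between $\cK_R$ and the identity kernel $\Delta_R$ are perfect over $R$ and commute with base change. Define the \emph{discriminant} $\Disc(\Phi)\subset\sB$ as the zero locus of all compositions:
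\[
\Delta_R[i]\to\cK_R\to\Delta_R[i],\qquad i\in\bbZ,
\]
regarded as elements of $\Hom(\Delta_R,\Delta_R)=R$. Convolving such maps shows that:
\begin{equation}\label{disc}
\Disc(\Phi\Psi)\subset\Disc(\Phi)\cup\Disc(\Psi),\quad \Disc(\Phi^{-1})=\Disc(\Phi),\quad \Disc(g\Phi g^{-1})=g\Disc(\Phi).
\end{equation}

For $W\in\{S_0,S\}$, we have $W\not\subset\Disc(\Phi)$ if and only if $\Phi_s$ is a shift for general $s\in W$. One direction is given by restricting the two maps to $W$. For the other, $\HH^1=0$ implies that an isomorphism with $\Delta[i]$ and its inverse lift from the residue field of any point to its local ring. For the same reason, it is enough to find a single point $s\in W$ where $\Phi_s$ is a shift. In particular, for all $\Phi\in G^0$:
\begin{equation}\label{support}
\beta^\perp\not\subset\Disc(\Phi),\qquad\text{and}\qquad \nu(\Phi)\ne0\implies\Pi^\perp\subset\Disc(\Phi).
\end{equation}

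Let $U\subset G$ be the group of those $\MM_L\in G$ for which $L$ is pulled back from $\bar X$. It is a lattice in $\exp(\beta\wedge(\NS(X)_\bbR\cap D^\perp))$ and fixes $\Pi$ pointwise.

\begin{lem}\label{unipotent}
For $u\in U$ and $\Phi\in G^0$, we have $\Pi^\perp\not\subset\Disc(\Phi^{-1}u^{-1}\Phi u)$.
\end{lem}

\begin{proof}
Let $u=\MM_L$, and suppose that the divisor in $S$ along which $L$ extends meets the set $S^\circ$ of $\Phi$ arbitrarily close to the origin. At such a point $s$, the bundle $L_s$ is pulled back from $\bar X_s$, so it commutes with the relative autoequivalence $\Phi'_s$. This proves the claim for all $L$ outside finitely many lines. These $L$ generate $U$, and by \eqref{disc} the $u$ satisfying the claim form a subgroup.
\end{proof}

By a \emph{plane} we now mean a $\Gamma$-translate of $\Pi$.

\begin{lem}\label{hyperplane}
Let $V$ be an irreducible component of $\Disc(\Phi)$ which contains $\Pi'^\perp$ for infinitely many planes $\Pi'$. Then $V=w^\perp$ for some $w\in N$ with $w^2<0$.
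\end{lem}

\begin{proof}
By \eqref{support}, $V$ is a divisor. Let $F$ be the lowest order homogeneous part of its equation. Suppose $\Pi'=\gamma\Pi$ and $\Pi'^\perp\subset V$. By Lemma \ref{unipotent} and \eqref{disc}, the group $\gamma U\gamma^{-1}$ permutes the finitely many components of $\Disc(\Phi)$ which contain $\Pi'^\perp$. So $F$ is invariant under the Zariski closure of this unipotent group. At a general $x\in N_\bbC$, the tangent space to its orbit is $(\Pi'+\bbC x)^\perp\subset N_\bbC$. Hence the gradient of $F$ in the directions of $N_\bbC$ lies in $\Pi'_\bbC+\bbC x$.

Since $\dim N\ge5$, a general $x$ does not lie in the sum of two given planes. So the gradient lies in $I_\bbC+\bbC x$, where $I$ is the intersection of all our planes. If $I=0$, then $F$ is invariant under $\SO(N_\bbC)$. But $F$ vanishes on $\Pi'^\perp$, whose $\SO(N_\bbC)$-orbit is dense, so this is impossible. Thus all the planes contain a common vector $w\ne0$. Then $V$ contains infinitely many hyperplanes of $w^\perp$, and so $V=w^\perp$. By \eqref{support}, $w$ is not proportional to $\gamma\beta$, so $w^2<0$.
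\end{proof}

\begin{thm}\label{conjugates}
For every $\Phi\in G^0$, the set $\{\nu(g^{-1}\Phi g):g\in\Aut(\cD(X))\}$ is finite.
\end{thm}

\begin{proof}
Since $G$ has finite index, it is enough to consider $g\in G$. Then $f(\gamma):=\nu(g^{-1}\Phi g)$ only depends on the image $\gamma\in\Gamma$. By Lemma \ref{parabolic}, $f$ takes finitely many values on the set of $\gamma$ with a given plane $\gamma\Pi$. By \eqref{support}, $f(\gamma)=0$ unless $\gamma\Pi^\perp\subset\Disc(\Phi)$. In view of Lemma \ref{hyperplane}, it remains to fix $w\in N$ with $w^2<0$ and treat the $\gamma$ with $w\in\gamma\Pi$.

The stabiliser $\Gamma_w$ is an arithmetic lattice in $\SO(2,m)$ with $m\ge3$. The groups $\gamma U\gamma^{-1}$ with $w\in\gamma\Pi$ generate an infinite normal subgroup $\Gamma'\subset\Gamma_w$, which has finite index by Margulis' theorem. So $\Gamma'$ is generated by a finite symmetric set of elements $u_1,\dots,u_r$ of these groups. It has finitely many orbits on rational isotropic lines in $w^\perp\cap N$, and hence on planes containing $w$.

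Lift each $u_i$ to the corresponding conjugate of an element of $U$, and put $\Psi_i:=\Phi^{-1}u_i^{-1}\Phi u_i$. By Lemma \ref{unipotent}, $\Disc(\Psi_i)$ fails to contain some hyperplane of $w^\perp$. So it contains only finitely many of them. By \eqref{support}, we have:
\[
f(u_i\gamma)-f(\gamma)=\nu(g^{-1}\Psi_ig)=0,
\]
whenever $\gamma\Pi$ contains $w$ and lies outside a certain finite set of planes. Enlarge this set so that it works for every $i$ and meets every $\Gamma'$-orbit of planes containing $w$. Starting from any $\gamma$ with $w\in\gamma\Pi$, we can multiply by generators until the plane first enters the finite set, and $f$ does not change along the way. So $f$ takes finitely many values.
\end{proof}

\begin{thm}\label{main}
Let $\Sigma$ be a projective K3 or Abelian surface whose N\'eron--Severi lattice has rank at least three and contains a hyperbolic plane, and let $X$ be $\Sigma^{[n]}$ or $K_n(\Sigma)$, respectively. There is an $n_0$, independent of $\Sigma$, such that for $n\ge n_0$ the group $G^0$ is not generated by finitely many conjugacy classes of $\Aut(\cD(X))$, and $\Aut(\cD(X))$ is not finitely generated.
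\end{thm}

\begin{proof}
Take $n_0$ from Lemma \ref{lattice}, and replace $X$ by the derived equivalent model of Proposition \ref{contraction}. By Theorem \ref{conjugates}, a subgroup of $G^0$ generated by finitely many conjugacy classes has finitely generated image under $\nu$. By Theorem \ref{quotient}, it is a proper subgroup.

If $\Aut(\cD(X))$ were finitely generated, then $G$ would be too. The arithmetic group $\Gamma=G/G^0$ is finitely presented, so $G^0$ would be the normal closure of a finite set. We have just excluded this.
\end{proof}

\subsection{A remark on small dimensions}
The triple $(e,f,g)=(2,3,4)$ itself satisfies Lemma \ref{lattice}, because all squares in that lattice are divisible by four. It has $\bv^2=152$, so Theorem \ref{main} holds for $\Sigma^{[77]}$ and $K_{75}(\Sigma)$. We have not tried to minimise $n$.

Our argument needs a wall with several competing decompositions of the Mukai vector, and it needs enough divisors for the groups $\Gamma_w$ to have higher rank. It says nothing about hyperk\"ahler fourfolds or about Picard rank one, where a description in the style of Bridgeland's conjecture remains possible. In large dimension, we do not know whether the relative autoequivalences of birational contractions, transported by deformations and derived equivalences, generate $G^0$ up to shifts.

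\begin{thebibliography}{MSYZ}
\bibitem[Add]{Add} N. Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. 3 (2016).
\bibitem[AS]{AS} E. Arbarello and G. Sacc\`a, \emph{Singularities of Bridgeland moduli spaces for K3 categories: an update}, arXiv:2307.07789.
\bibitem[ABP]{ABP} D. Arinkin, J. Block and T. Pantev, \emph{$*$-Quantizations of Fourier--Mukai transforms}, Geom. Funct. Anal. 23 (2013).
\bibitem[BL]{BL} B. Bakker and C. Lehn, \emph{A global Torelli theorem for singular symplectic varieties}, J. Eur. Math. Soc. 23 (2021).
\bibitem[BK]{BK} S. Barannikov and M. Kontsevich, \emph{Frobenius manifolds and formality of Lie algebras of polyvector fields}, Int. Math. Res. Not. (1998).
\bibitem[BB]{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).
\bibitem[BM1]{BM1} A. Bayer and E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
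\bibitem[BM2]{BM2} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing}, Invent. Math. 198 (2014).
\bibitem[Bea]{Bea} A. Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, Progr. Math. 39 (1983).
\bibitem[Bec]{Bec} T. Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos. Math. 159 (2023).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BMi]{BMi} Y. Benoist and S. Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).
\bibitem[Blo]{Blo} J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).
\bibitem[Bri]{Bri} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
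\bibitem[CF]{CF} A. Cattaneo and L. Fu, \emph{Finiteness of Klein actions and real structures on compact hyperk\"ahler manifolds}, Math. Ann. 375 (2019).
\bibitem[Cau]{Cau} S. Cautis, \emph{Flops and about: a guide}, in Derived categories in algebraic geometry, Eur. Math. Soc. (2012).
\bibitem[Dav]{Dav} B. Davison, \emph{Purity and 2-Calabi--Yau categories}, arXiv:2106.07692.
\bibitem[DWZ]{DWZ} W. Donovan, C. Wang and N. Zhang, \emph{The D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, arXiv:2611.04118.
\bibitem[HLS]{HLS} D. Halpern-Leistner and S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).
\bibitem[HTs]{HTs} B. Hassett and Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).
\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).
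\bibitem[HT]{HT} D. Huybrechts and R. Thomas, \emph{$\bbP$-objects and autoequivalences of derived categories}, Math. Res. Lett. 13 (2006).
\bibitem[Kel]{Kel} B. Keller, \emph{Bimodule complexes via strong homotopy actions}, Algebr. Represent. Theory 3 (2000).
\bibitem[KMV]{KMV} B. Keller, D. Murfet and M. Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011).
\bibitem[Kon]{Kon} M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001).
\bibitem[Kru]{Kru} A. Krug, \emph{On derived autoequivalences of Hilbert schemes and generalized Kummer varieties}, Int. Math. Res. Not. (2015).
\bibitem[KM]{KM} A. Krug and C. Meachan, \emph{Universal functors on symmetric quotient stacks of Abelian varieties}, arXiv preprint (2017).
\bibitem[Low]{Low} W. Lowen, \emph{Obstruction theory for objects in abelian and derived categories}, Comm. Algebra 33 (2005).
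\bibitem[LV]{LV} W. Lowen and M. Van den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. 198 (2005).
\bibitem[Mar]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).
\bibitem[MSYZ]{MSYZ} D. Maulik, J. Shen, Q. Yin and R. Zhang, \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, Invent. Math. (2025).
\bibitem[MW]{MW} M. McBreen and B. Webster, \emph{Homological mirror symmetry for hypertoric varieties I}, Geom. Topol. 28 (2024).
\bibitem[Mea]{Mea} C. Meachan, \emph{Derived autoequivalences of generalised Kummer varieties}, Math. Res. Lett. 22 (2015).
\bibitem[MYY]{MYY} H. Minamide, S. Yanagida and K. Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).
\bibitem[MV]{MV} I. Musson and M. Van den Bergh, \emph{Invariants under tori of rings of differential operators and related topics}, Mem. Amer. Math. Soc. 136 (1998).
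\bibitem[Ogu]{Ogu} K. Oguiso, \emph{No cohomologically trivial nontrivial automorphism of generalized Kummer manifolds}, Nagoya Math. J. 239 (2020).
\bibitem[Orl]{Orl} D. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. 66 (2002).
\bibitem[Plo]{Plo} D. Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. 216 (2007).
\bibitem[Pri]{Pri} J. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).
\bibitem[Ric]{Ric} J. Rickard, \emph{Lifting theorems for tilting complexes}, J. Algebra 142 (1991).
\bibitem[SV]{SV} \v S. \v Spenko and M. Van den Bergh, \emph{Tilting bundles on hypertoric varieties}, Int. Math. Res. Not. (2021).
\bibitem[Tae]{Tae} L. Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).
\bibitem[Tod]{Tod} Y. Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).
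\bibitem[Wei]{Wei} Z. Wei, \emph{Deformations of cohesive modules on compact complex manifolds}, arXiv:2308.01266.
\bibitem[Yos]{Yos} K. Yoshioka, \emph{Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, Adv. Stud. Pure Math. 69 (2016).
\end{thebibliography}
\end{document}
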